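# On the finite time collapse of Langmuir waves for the three dimensional Zakharov system

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct smooth finite energy solutions of the scalar Zakharov system in $\mathbb R^3$ which blow up in finite time. They follow the supersonic self-similar law predicted by Zakharov in 1972: the wave stays in the ground state of a density well whose width shrinks like $(T-t)^{2/3}$. The finitely many blow-up points, and the mass concentrated at each of them, can be prescribed arbitrarily. The proof uses no spectral assumption and no numerical input.

## 1. Introduction

### 1.1. Setting of the problem

The Zakharov system
$$
i\partial_tu+\Delta u=nu,\qquad \partial_t^2n-\Delta n=\Delta|u|^2,\qquad x\in\mathbb R^3, \tag{1.1}
$$
couples the complex envelope $u$ of a Langmuir wave to the real fluctuation $n$ of the ion density in a plasma. It is the scalar form of the model introduced in [Z] to describe wave collapse; see [SS] for the physical background. It conserves the mass $\|u\|_{L^2}^2$ and the energy
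$$
\int\Big(|\nabla u|^2+n|u|^2+\tfrac12n^2\Big)dx+\tfrac12\|\partial_tn\|_{\dot H^{-1}}^2 .
$$

We use the following facts on the Cauchy problem [OT, BC, GTV]. For each integer $s\ge1$, data $(u,n,\partial_tn)\in H^{s+1}\times H^s\times H^{s-1}$ generate a unique local solution in this space. It can be continued as long as its norm stays bounded, and higher regularity is propagated.

Finite time blow-up is known in the two neighbouring dimensions. In the plane, Glangetas and Merle [GM] found exact self-similar solutions, and the stability of self-similar blow-up is treated by Ghoul, Liu and Masmoudi [GLM]. In dimension four, blow-up solutions were constructed by Krieger and Schmid [KS].

In dimension three, Merle [M2] proved that radial solutions of negative energy blow up *in finite or infinite time*. Guo, Nakanishi and Wang [GNW] extended this alternative to the unstable side of the region below the ground state. These virial arguments do not decide which case occurs. The existence of finite time blow-up in $\mathbb R^3$ is a long-standing question, and we know of no earlier finite energy example.

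### 1.2. Wave/cavity interaction

The system is time reversible. We place the singularity at $t=0$ and work with $t>0$.

Zakharov's scenario is the following. The density forms a well of width $\lambda$ and depth $\lambda^{-2}$. The wave is a bound state of this well with fixed mass, so that $|u|^2\sim\lambda^{-3}$. If the walls move faster than sound, $\Delta n$ is negligible, and balancing $\partial_t^2n$ against $\Delta|u|^2$ gives $\lambda\sim t^{2/3}$. This is consistent, because $\lambda/t\to\infty$ and the period $\lambda^2$ of the bound state is much shorter than $t$. The regime was studied formally and numerically in [ZS, LPSSW].

Our aim is to produce exact solutions in this regime. We follow the method used by Naumkin and Raphaël [NR] for a soliton in a slowly decaying external potential. One solves elliptic problems to approximate the solution to arbitrary order. One then integrates away from the limiting time, with an energy estimate whose polynomial loss is beaten by the order of the approximation. In our problem the potential is itself an unknown, and it becomes infinitely deep.

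### 1.3. The self-similar profile

Let $D=y\cdot\nabla$ and let $\mathcal S$ be the Schwartz class. Let $S^b$ be the space of smooth functions such that $|\partial^\alpha f(y)|\le C_\alpha\langle y\rangle^{b-|\alpha|}$ for all $\alpha$.

**Definition 1.1.** A *profile* is a pair of real radial functions $P\in\mathcal S$, $N\in S^{-2}$ on $\mathbb R^3$ such that $P>0$ and
$$
\Delta P-P=NP,\qquad (2D+4)(2D+7)N=9\Delta(P^2). \tag{1.2}
$$

**Lemma 1.2.** *A profile exists.*

The existence of solutions to (1.2) is due to Masselin [Ms]. To keep the paper self-contained, we prove the precise statement that we need in Section 5.

### 1.4. Statement of the result

We write $H^\infty=\bigcap_sH^s(\mathbb R^3)$.

**Theorem 1.3.** *Let $(P,N)$ be a profile. Let $x_1,\dots,x_K\in\mathbb R^3$ be distinct, let $M_1,\dots,M_K>0$, and let $u^*\in H^\infty$ vanish near each $x_k$. Set*
$$
A_k=\frac{\sqrt{M_k}}{\|P\|_{L^2}},\qquad \lambda_k(t)=(A_kt)^{2/3}.
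$$
*Then there are $T>0$ and a finite energy solution $(u,n)\in C^\infty((0,T];H^\infty\times H^\infty)$ of (1.1) of the form*
$$
u=u^*+\frac1t\sum_{k=1}^KP\Big(\frac{x-x_k}{\lambda_k(t)}\Big)e^{-3it/\lambda_k^2(t)}+\tilde u,\qquad
n=\sum_{k=1}^K\frac1{\lambda_k^2(t)}N\Big(\frac{x-x_k}{\lambda_k(t)}\Big)+\tilde n,
$$
*where*
$$
\lim_{t\downarrow0}\Big(\|\tilde u\|_{L^2}+t^{2/3}\|\nabla\tilde u\|_{L^2}+t\|\tilde u\|_{L^\infty}+t^{1/3}\|\tilde n\|_{L^2}+t^{4/3}\|\tilde n\|_{L^\infty}\Big)=0 .
$$
*If $K=1$, $x_1=0$ and $u^*$ is radial, the solution is radial.*

*Comments on the result.*

*1. Blow-up rates.* The pair $(\bar u(T-t),n(T-t))$ solves (1.1) on $[0,T)$ with smooth finite energy data, and blows up at time $T$. Its norms $\|\nabla u\|_{L^2}$, $\|u\|_{L^\infty}$ and $\|n\|_{L^\infty}$ are asymptotic to positive multiples of $(T-t)^{-2/3}$, $(T-t)^{-1}$ and $(T-t)^{-4/3}$.

*2. Concentration of mass.* As $t\downarrow0$,
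$$
|u(t)|^2\rightharpoonup|u^*|^2+\sum_kM_k\delta_{x_k}.
$$
In contrast with the planar case, there is no minimal mass for blow-up. When $u^*=0$, all of the mass collapses.

*3. Overview of the proof.* We expand in powers of $t^{1/3}$ and $\log t$. The Schrödinger equation is solved adiabatically, as in the linear theory [N]. This leaves a nonlocal equation for the well at each order. We invert it meromorphically in the order, so that possible resonances only create logarithms.

The next step is to compare with exact solutions. A direct Gronwall argument at the rate $\|n\|_{L^\infty}$ would cost $\exp(Ct^{-1/3})$, which no expansion in powers can absorb. The Hessian of the energy is also far from positive in the supersonic regime. We add to it the term $t^{-2}\|m\|_{\dot H^{-1}}^2$, where $m$ is the error on the density. This restores coercivity and gives a growth rate $C/t$, hence a polynomial loss.

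*4. Origin of the tools.* The scheme of [NR] is adapted from Krieger, Martel and Raphaël [KMR], and its compactness step goes back to Merle [M1]. It was applied to supercritical NLS blow-up in [MRS]. The addition of a regular part which is flat at the singularity is an idea of Bourgain and Wang [BW]. Differentiating in time to avoid the loss of derivatives in (1.1) is due to Ozawa and Tsutsumi [OT].

Two questions are left open. One is the stability of these solutions, which the numerics of [LPSSW] suggest for the lowest profile. The other is whether *every* solution of negative energy blows up in finite time.

Section 2 contains the construction of the approximate solution. In Section 3 we deduce Theorem 1.3 from a uniform estimate, which is proved in Section 4. The profile is constructed in Section 5, and the linearized operator is inverted in Section 6.

### Notations

We set $\langle f,g\rangle=\int f\bar g$, $(f,g)=\operatorname{Re}\langle f,g\rangle$, $\|\cdot\|_p=\|\cdot\|_{L^p}$ and $\Box=\partial_t^2-\Delta$. The tensor of all derivatives of order $s$ is $\nabla^s$. A quantity is $O(t^\infty)$ if it is $O(t^q)$ for every $q$.

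A function $h(t,x)$ is *flat* if every norm $\|\partial_t^ih(t)\|_{H^s}$ is $O(t^\infty)$. It is *tempered* if each of these norms is bounded by some negative power of $t$. The product of a flat function and a tempered one is flat.

For a vector space $X$, we denote by $X[\ell]$ the polynomials in $\ell$ with coefficients in $X$.

## 2. Approximate solutions

### 2.1. First order approximation

Fix $A>0$. We set $\tau=(At)^{1/3}$, $y=x/\tau^2$, and
$$
u=t^{-1}e^{i\theta(t)}W(\tau,y),\qquad n=\tau^{-4}\Phi(\tau,y),\qquad\theta'(t)=\tau^{-4}\omega(\tau),
$$
with $\Phi$ and $\omega$ real. In these variables $\partial_t=\frac A3\tau^{-3}\mathbf D$, where $\mathbf D=\tau\partial_\tau-2D$. Therefore
$$
i\partial_tu+\Delta u-nu=A\tau^{-7}e^{i\theta}\mathcal E_1,\qquad \Box n-\Delta|u|^2=\tfrac{A^2}9\tau^{-10}\mathcal E_2, \tag{2.1}
$$
where
$$
\begin{aligned}
\mathcal E_1&=\tfrac{iA}3\tau(\mathbf D-3)W+\Delta W-(\omega+\Phi)W,\\
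\mathcal E_2&=(\mathbf D-4)(\mathbf D-7)\Phi-9A^{-2}\tau^2\Delta\Phi-9\Delta|W|^2 .
\end{aligned}
$$
By (1.2), the choice $(W,\Phi,\omega)=(P,N,1)$ gives
$$
\mathcal E_1=-\tfrac{iA}3\tau(2D+3)P,\qquad\mathcal E_2=-9A^{-2}\tau^2\Delta N. \tag{2.2}
$$
Since $2D+3$ is skew-adjoint on $L^2(\mathbb R^3)$, we have in general
$$
\operatorname{Im}\langle\mathcal E_1,W\rangle=\tfrac A6\tau^2\partial_\tau\|W\|_2^2. \tag{2.3}
$$

The operator $H=-\Delta+1+N$ has essential spectrum $[1,\infty)$, and $HP=0$ with $P>0$. Thus $0$ is its lowest eigenvalue, and it is simple and isolated. Hence, for some $c>0$,
$$
(Hf,f)\ge c\|f\|_{H^1}^2-c^{-1}|\langle f,P\rangle|^2,\qquad f\in H^1. \tag{2.4}
$$
Let $\Pi$ be the orthogonal projection onto $P^\perp$, and let $R=(H|_{P^\perp})^{-1}\Pi$. Then $R$ maps $H^s$ to $H^{s+2}$. It also preserves $\mathcal S$, because each use of the identity $Rf=(1-\Delta)^{-1}(\Pi f-NRf)$ gains two powers of decay.

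### 2.2. Refined approximation

The corrections to the well are governed by
$$
\mathcal L(z)\Phi=(2D+4-z)(2D+7-z)\Phi+\mathcal K\Phi,\qquad\mathcal K\Phi=18\Delta\big(P\,R(P\Phi)\big).
$$
For $j\ge0$, let $\Sigma_j$ be the space of real radial functions which belong to $S^b$ for every $b>j/2-2$.

**Lemma 2.1.** *For every integer $j\ge1$ and every $g\in\Sigma_j[\ell]$, there is $\Phi\in\Sigma_j[\ell]$ such that $\mathcal L(j+\partial_\ell)\Phi=g$.*

**Proof.** See Section 6. ∎

From now on $\ell=\log\tau$.

**Lemma 2.2.** *There are radial $W_j\in\mathcal S[\ell]$, $\Phi_j\in\Sigma_j[\ell]$ and $\omega_j\in\mathbb R[\ell]$, $j\ge0$, with*
$$
(W_0,\Phi_0,\omega_0)=(P,N,1),\qquad\Phi_1=0,\qquad\omega_1=0,
$$
*and with the following property. For each $j\ge1$, evaluate $\mathcal E_1$, $\mathcal E_2$ and $\|W\|_2^2-\|P\|_2^2$ at*
$$
(W^{<j},\Phi^{<j},\omega^{<j})=\sum_{i<j}\tau^i(W_i,\Phi_i,\omega_i).
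$$
*The resulting polynomials in $(\tau,\ell)$ are divisible by $\tau^j$.*

**Proof.** The case $j=1$ is (2.2). Assume the property at order $j$, and let $f_j$, $g_j$, $\mu_j$ be the coefficients of $\tau^j$ in the three polynomials.

We have $f_j\in\mathcal S[\ell]$. Also $g_j+9A^{-2}\Delta\Phi_{j-2}\in\mathcal S[\ell]$, with the convention $\Phi_{-1}=0$, and so $g_j\in\Sigma_j[\ell]$. The right side of (2.3) is divisible by $\tau^{j+1}$. Comparing the coefficients of $\tau^j$ gives
$$
(\operatorname{Im}f_j,P)=0. \tag{2.5}
$$

We now add $\tau^j(X+iY,\Phi_j,\omega_j)$, with $X,Y$ real. The three coefficients become
$$
\begin{aligned}
&f_j-H(X+iY)-(\omega_j+\Phi_j)P,\\
&g_j+(2D+4-j-\partial_\ell)(2D+7-j-\partial_\ell)\Phi_j-18\Delta(PX),\\
&\mu_j+2(X,P).
\end{aligned}
$$
Put $X^0=R\operatorname{Re}f_j-\mu_jP/(2\|P\|_2^2)$. For any $\Phi_j$, the choice
$$
X=X^0-R(P\Phi_j),\qquad Y=R\operatorname{Im}f_j,\qquad\omega_j=\frac{(\operatorname{Re}f_j-P\Phi_j,P)}{\|P\|_2^2}
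$$
cancels the first and third coefficients, by (2.5). The second one vanishes if
$$
\mathcal L(j+\partial_\ell)\Phi_j=18\Delta(PX^0)-g_j,
$$
and Lemma 2.1 solves this equation. For $j=1$ we have $\operatorname{Re}f_1=g_1=\mu_1=0$, so we may take $\Phi_1=0$, and then $\omega_1=0$. ∎

### 2.3. Summation and gluing

Choose $r_0>0$ such that the balls $B(x_k,2r_0)$ are disjoint and $u^*$ vanishes on them. Let $(u_0,n_0)$ be the smooth local solution of (1.1) with data $(u^*,0,0)$ at $t=0$. Set $\lambda=t^{2/3}$.

**Lemma 2.3.** *There are $T_1\in(0,1]$ and, for $1\le k\le K$, tempered functions $u_k=e^{i\theta_k(t)}U_k$ and $n_k$ on $(0,T_1]\times\mathbb R^3$ with the following properties. They are supported in $B(x_k,r_0)$ and radial about $x_k$, and $\theta_k,n_k$ are real.*

*(i) Let $u_a=\sum_{k=0}^Ku_k$ and $n_a=\sum_{k=0}^Kn_k$. The errors*
$$
f_k=(i\partial_t+\Delta-n_a)u_k\quad(0\le k\le K),\qquad g=\Box n_a-\Delta|u_a|^2
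$$
*are flat, and so are the products $u_0\bar u_k$, $k\ge1$. Moreover $\|g\|_{\dot H^{-1}}=O(t^\infty)$.*

*(ii) As $t\downarrow0$,*
$$
tU_k(t,x_k+\lambda_k\cdot)\to P\ \text{ in }\mathcal S,\qquad\lambda_k^2n_k(t,x_k+\lambda_k\cdot)\to N\ \text{ in }L^2\cap L^\infty,
$$
$$
\lambda_k^2\theta_k'\to1,\qquad\theta_k+3t\lambda_k^{-2}\to0 .
$$

*(iii) The functions $t^2(\partial_tU_k)(t,x_k+\lambda_k\cdot)$ are bounded in $\mathcal S$, and $|\theta_k''|+\|\partial_tn_k\|_\infty\lesssim t^{-1}\lambda^{-2}$.*

**Proof.** We first construct one bubble, with $A=A_k$ and $x_k=0$.

*Step 1. Summation.* Let $\mathcal O=\{0<\tau\le1,\ |y|\le2/\tau\}$. Since $\Phi_j\in\Sigma_j[\ell]$,
$$
|(\tau\partial_\tau)^i\partial_y^\alpha(\tau^j\Phi_j)|\lesssim\tau^{j/2-1/4}\langle y\rangle^{-2-|\alpha|}\quad\text{on }\mathcal O .
$$
Similarly, $(\tau\partial_\tau)^i(\tau^jW_j)=O(\tau^{j-1/4})$ in $\mathcal S$, and the same holds for $\tau^j\omega_j$.

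For $j\ge1$, multiply the $j$-th terms by $\chi_0(L_j\tau)$, where $\chi_0\in C_c^\infty(\mathbb R)$ equals $1$ near $0$. The $\tau\partial_\tau$ derivatives of these factors are bounded independently of $L_j$. If $L_j\to\infty$ fast enough, the usual proof of Borel's lemma shows that the sums $(W,\Phi,\omega)$ satisfy, for all $j\ge1$ and all $i,\alpha$,
$$
\begin{gathered}
(\tau\partial_\tau)^i(W-W^{<j})=O(\tau^{j-1/2})\ \text{in }\mathcal S,\qquad(\tau\partial_\tau)^i(\omega-\omega^{<j})=O(\tau^{j-1/2}),\\
|(\tau\partial_\tau)^i\partial_y^\alpha(\Phi-\Phi^{<j})|\lesssim\tau^{(j-1)/2}\langle y\rangle^{-2-|\alpha|}\ \text{ on }\mathcal O .
\end{gathered} \tag{2.6}
$$
At the partial sums of order $j$, Lemma 2.2 gives $\mathcal E_1=O(\tau^{j-1})$ in $\mathcal S$ and
$$
\mathcal E_2=-9A^{-2}\big(\tau^j\Delta\Phi_{j-2}+\tau^{j+1}\Delta\Phi_{j-1}\big)+O(\tau^{j-1}),
$$
with the same bounds for the $\tau\partial_\tau$ derivatives. Since $j$ is arbitrary, the errors $\mathcal E_1,\mathcal E_2$ of $(W,\Phi,\omega)$ are $O(\tau^\infty)$ on $\mathcal O$, together with all their derivatives.

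As $\omega_1=0$, we have $\omega-1=O(\tau^{3/2})$. Thus $\tau^{-4}(\omega-1)=O(t^{-5/6})$ is integrable, and
$$
\theta_k(t)=-3t\tau^{-4}+\int_0^t\tau^{-4}(\omega-1)\,dt'
$$
satisfies $\theta_k'=\tau^{-4}\omega$.

*Step 2. Cutting off the well.* Let $\chi$ be smooth and radial, equal to $1$ for $|x|\le1$ and to $0$ for $|x|\ge2$. Put
$$
U_k=t^{-1}\chi(x/\tau)W(\tau,x/\tau^2),\qquad n^\sharp=\tau^{-4}\Phi(\tau,x/\tau^2),\qquad g^c=[\Box,\chi(x/\tau)]\,n^\sharp .
$$
The commutator $g^c$ is supported in $\tau\le|x|\le2\tau$. In this region (2.6) gives $|(t\partial_t)^i\partial_x^\alpha n^\sharp|\lesssim\tau^{-2-|\alpha|}$. Since $t\lesssim\tau$, it follows that
$$
|(t\partial_t)^i\partial_x^\alpha g^c|\lesssim t^{-2}\tau^{-2-|\alpha|},\qquad\|\widehat{g^c}\|_1\lesssim t^{-2}\tau^{-2},\qquad\|g^c\|_2\lesssim t^{-2}\tau^{-1/2}.
$$
We remove this error exactly by setting
$$
n^c(t)=-\int_t^{T_1}\frac{\sin((t'-t)|\nabla|)}{|\nabla|}g^c(t')\,dt',\qquad n_k=\chi(x/\tau)n^\sharp+n^c .
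$$
Then $\Box n^c=-g^c$ and $n^c$ is tempered. The multiplier is bounded by $t'$, and its $t$ derivative by $1$. Hence
$$
\|n^c\|_\infty+t\|\partial_tn^c\|_\infty\lesssim\tau^{-2},\qquad\|n^c\|_2\lesssim\tau^{-1/2}. \tag{2.7}
$$
Take $T_1$ so small that $t\le\tau(t)/2$ on $(0,T_1]$ and $3\tau(T_1)<\min(r_0,1)$. By finite speed of propagation, $n^c(t)$ is supported in $\tau(t)/2\le|x|\le3\tau(T_1)$.

Since $\lambda_k=\tau^2$, statements (ii) and (iii) follow from (2.6) with $j=1,2$ and from (2.7).

The pair $(u_k,n_k)$ solves (1.1) up to flat errors supported in $|x|\le2\tau$. For $|x|\le\tau/2$ this is Step 1 together with (2.1). For $|x|\ge\tau/2$ we have $|y|\ge1/(2\tau)$, so every term containing $W$ is $O(t^\infty)$ with all its derivatives. The remaining term $\Box n_k=\chi(x/\tau)\Box n^\sharp$ is then controlled by (2.1) and Step 1.

*Step 3. Gluing.* By (1.1), all time derivatives of $(u_0,n_0)$ at $t=0$ vanish on $B(x_k,2r_0)$. By Taylor's formula, $u_0$, $n_0$ and their derivatives are $O(t^\infty)$ on these balls. Their products with the bubbles are therefore flat. Different bubbles have disjoint supports. This proves the flatness statements in (i). Finally, $g$ is supported in a fixed bounded set, and $L^{6/5}(\mathbb R^3)\subset\dot H^{-1}$. ∎

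## 3. Proof of Theorem 1.3

Take a sequence $t_\nu\downarrow0$. Let $(u^\nu,n^\nu)$ be the smooth solution of (1.1) with the same Cauchy data as $(u_a,n_a)$ at $t=t_\nu$. Omitting the index $\nu$, we write
$$
\varepsilon=u^\nu-u_a,\qquad m=n^\nu-n_a,
$$
$$
\mathcal X_s=\|\varepsilon\|_{H^{s+1}}+\|m\|_{H^s}+\big\||\nabla|^{-1}\partial_tm\big\|_{H^s}.
$$

**Lemma 3.1.** *There is $T\in(0,T_1]$ such that, whenever $t_\nu<T$, the solution $(u^\nu,n^\nu)$ exists on $[t_\nu,T]$ and*
$$
\mathcal X_s(t)\le C_{s,q}\,t^q\qquad\text{for all }s,q\in\mathbb N,\ t\in[t_\nu,T]. \tag{3.1}
$$
*The time $T$ and the constants $C_{s,q}$ do not depend on $\nu$.*

Lemma 3.1 is proved in Section 4. We now deduce the theorem.

By (3.1) and the equations, all time derivatives of $(u^\nu,n^\nu)$ are bounded in every $H^s$ on compact subintervals of $(0,T]$. By the Arzelà–Ascoli theorem, a subsequence converges in $C^\infty_{\rm loc}((0,T]\times\mathbb R^3)$ to a solution $(u,n)$ of (1.1). The bounds pass to the limit by weak lower semicontinuity. Thus $(u,n)\in C^\infty((0,T];H^\infty\times H^\infty)$, and $(u-u_a,n-n_a)$ satisfies (3.1).

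The energy is finite. Indeed, $\partial_tn_k$ is smooth and compactly supported for $k\ge1$, while $\partial_tn_0=\int_0^t\Delta(n_0+|u_0|^2)\,dt'$. All of these functions lie in $\dot H^{-1}$.

The asymptotics follow from (3.1), from Lemma 2.3(ii), and from the convergence $(u_0,n_0)(t)\to(u^*,0)$ in $H^\infty$. In the radial case each $(u^\nu,n^\nu)$ is radial by uniqueness, and so is the limit. ∎

## 4. A priori estimates. Proof of Lemma 3.1

With $f=\sum_{k=0}^Kf_k$, the errors solve
$$
i\partial_t\varepsilon=(-\Delta+n_a)\varepsilon+mu_a+m\varepsilon-f, \tag{4.1}
$$
$$
\Box m=\Delta\big(2\operatorname{Re}(\bar u_a\varepsilon)+|\varepsilon|^2\big)-g, \tag{4.2}
$$
with zero data at $t_\nu$. Integrating (4.2) in time shows that $\partial_tm$ and $m$ belong to $\dot H^{-1}$.

Throughout this section we assume that, for some $q\ge1$ and $B\ge1$,
$$
\mathcal X_3(t)\le\min(1,Bt^q)\qquad\text{on an interval }[t_\nu,t^*]. \tag{4.3}
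$$
No constant below depends on $\nu$ or $t^*$. The constants $a_0,a_1,\dots$ are also independent of $q$ and $B$.

We use Gronwall's lemma in the following form. If $y\ge0$ and $r\ge a+1$, then
$$
y'\le(a/t+C)y+Ct^{r-1},\quad y(t_\nu)\le Ct_\nu^r\qquad\Longrightarrow\qquad y(t)\lesssim t^r. \tag{4.4}
$$

### 4.1. Control of the modulation parameters

The bubbles have disjoint supports, so we may decompose
$$
\varepsilon=\sum_{k=1}^Kc_ku_k+\xi,\qquad c_k=\frac{\langle\varepsilon,u_k\rangle}{\|u_k\|_2^2}\in\mathbb C,\qquad\langle\xi,u_k\rangle=0 .
$$
Here $\|u_k\|_2^2\to M_k$ and $\frac d{dt}\|u_k\|_2^2=2\operatorname{Im}\langle f_k,u_k\rangle=O(t^\infty)$. By (4.1),
$$
i\frac d{dt}\langle\varepsilon,u_k\rangle=\langle mu_a+m\varepsilon-f,u_k\rangle-\langle\varepsilon,f_k\rangle .
$$
Lemma 2.3(i) and (4.3) then give
$$
ic_k'=\kappa_k+r_k,\qquad\kappa_k=\frac{\int m|u_k|^2}{\|u_k\|_2^2},\qquad|r_k|\lesssim t^{2q}. \tag{4.5}
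$$
Since $\kappa_k$ is real and $c_k(t_\nu)=0$,
$$
|\operatorname{Re}c_k|\lesssim t^{2q}. \tag{4.6}
$$

In terms of $\xi$, the equations become
$$
i\partial_t\xi=(-\Delta+n_a)\xi+mu_a-\sum_k\kappa_ku_k+F_1,\qquad\Box m=2\Delta\operatorname{Re}(\bar u_a\xi)+F_2, \tag{4.7}
$$
where
$$
F_1=m\varepsilon-f-\sum_k(r_ku_k+c_kf_k),\qquad F_2=\Delta\Big(|\varepsilon|^2+2\sum_k\operatorname{Re}(c_k\bar u_au_k)\Big)-g .
$$
The function $\bar u_au_k-|u_k|^2$ is flat. Hence the phase shift $\operatorname{Im}c_k$ contributes only $O(t^\infty)$ to $F_2$. Using (4.6) and $\|\nabla|u_k|^2\|_2\lesssim t^{-1}\lambda^{-1}$, we obtain
$$
\|F_1\|_2\lesssim t^{2q},\qquad\|F_2\|_{\dot H^{-1}}\lesssim t^{2q-2}. \tag{4.8}
$$

### 4.2. Control of the error in the energy space

Fix smooth real functions $\varphi_1,\dots,\varphi_K$ with bounded derivatives, such that $\sum_k\varphi_k^2=1$ and $\varphi_k=1$ on $B(x_k,r_0)$. Set
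$$
\Omega(t,x)=\sum_k\varphi_k^2(x)\theta_k'(t),\qquad H_t=-\Delta+n_a+\Omega,\qquad\partial_t^\Omega=\partial_t-i\Omega .
$$
For $k\ge1$ we have $\partial_t^\Omega u_k=e^{i\theta_k}\partial_tU_k$. Also $\partial_t^\Omega u_0=O(\lambda^{-2})$ in $W^{1,\infty}$. Lemma 2.3 therefore gives
$$
\begin{gathered}
\|u_a\|_\infty+\lambda\|\nabla u_a\|_\infty\lesssim t^{-1},\qquad\|\partial_t^\Omega u_a\|_\infty+\lambda\|\nabla\partial_t^\Omega u_a\|_\infty\lesssim t^{-2},\\
\|\partial_t^\Omega u_k\|_2\lesssim t^{-1}\ \ (k\ge1),\qquad\|\partial_t(n_a+\Omega)\|_\infty\lesssim t^{-1}\lambda^{-2},\qquad\|\nabla\Omega\|_\infty\lesssim\lambda^{-2}.
\end{gathered} \tag{4.9}
$$
For a large constant $L$, we define
$$
\mathcal G=(H_t\xi,\xi)+2(mu_a,\xi)+\tfrac12\|m\|_2^2+\tfrac12\|\partial_tm\|_{\dot H^{-1}}^2+Lt^{-2}\|m\|_{\dot H^{-1}}^2 .
$$
We compare it with
$$
\mathcal N^2=\|\xi\|_\lambda^2+\|m\|_2^2+\|\partial_tm\|_{\dot H^{-1}}^2+t^{-2}\|m\|_{\dot H^{-1}}^2,\qquad\|\xi\|_\lambda^2=\|\nabla\xi\|_2^2+\lambda^{-2}\|\xi\|_2^2 .
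$$

**Lemma 4.1.** *There are $L$, $c_0>0$, $a_0$ and $T_2\in(0,T_1]$, independent of $q$ and $B$, such that the following holds on $[t_\nu,t^*]$ if $t^*\le T_2$.*

*(i) (Coercivity) $c_0\mathcal N^2\le\mathcal G\le c_0^{-1}\mathcal N^2$.*

*(ii) (Energy estimate) $\mathcal G'\le a_0t^{-1}\mathcal G+Ct^{3q-2}$.*

**Proof.** *(i)* The IMS localization formula reads
$$
(H_t\xi,\xi)=\sum_{k=1}^K\big((-\Delta+n_k+\theta_k')\varphi_k\xi,\varphi_k\xi\big)+\int\Big(n_0-\sum_k|\nabla\varphi_k|^2\Big)|\xi|^2 .
$$
The last integral is $O(\|\xi\|_2^2)=O(\lambda^2\|\xi\|_\lambda^2)$.

In the variable $y=(x-x_k)/\lambda_k$, Lemma 2.3(ii) shows that the $k$-th operator is $\lambda_k^{-2}(H+o(1))$, where $o(1)$ is a potential tending to zero in $L^\infty$. The function $\varphi_k\xi$ is orthogonal to $U_k$, whose rescaling tends to $P$ in $L^2$. By (2.4), for small $t$,
$$
(H_t\xi,\xi)\ge c\|\xi\|_\lambda^2 .
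$$
The reverse bound follows from $\|n_a+\Omega\|_\infty\lesssim\lambda^{-2}$. By (4.9), the coupling term satisfies
$$
|(mu_a,\xi)|\le\|m\|_{\dot H^{-1}}\|\nabla(\bar u_a\xi)\|_2\lesssim t^{-1}\|m\|_{\dot H^{-1}}\|\xi\|_\lambda .
$$
Young's inequality gives (i) once $L$ is large.

*(ii)* For any functions $v,w$ we have
$$
\partial_t\operatorname{Re}(\bar vw)=\operatorname{Re}\big(\overline{\partial_t^\Omega v}\,w+\bar v\,\partial_t^\Omega w\big).
$$
Moreover,
$$
\frac d{dt}\|\nabla\xi\|_2^2=2(-\Delta\xi,\partial_t^\Omega\xi)+2(\nabla\xi,i\xi\nabla\Omega).
$$
Therefore
$$
\begin{aligned}
\mathcal G'={}&2(H_t\xi+mu_a,\partial_t^\Omega\xi)+\int\partial_tm\,\Big[2\operatorname{Re}(\bar u_a\xi)+m+(-\Delta)^{-1}\partial_t^2m\Big]\\
&+2(\nabla\xi,i\xi\nabla\Omega)+\int\partial_t(n_a+\Omega)|\xi|^2+2(m\,\partial_t^\Omega u_a,\xi)+L\frac d{dt}\big(t^{-2}\|m\|_{\dot H^{-1}}^2\big).
\end{aligned} \tag{4.10}
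$$

By (4.9), the four terms on the second line are bounded above by constant multiples of
$$
\lambda^{-1}\|\xi\|_\lambda^2,\qquad t^{-1}\|\xi\|_\lambda^2,\qquad t^{-2}\|m\|_{\dot H^{-1}}\|\xi\|_\lambda,\qquad t^{-2}\|m\|_{\dot H^{-1}}\|\partial_tm\|_{\dot H^{-1}} .
$$
Each of these is at most $t^{-1}\mathcal N^2$.

By (4.7), the square bracket in (4.10) equals $(-\Delta)^{-1}F_2$. By (4.3) and (4.8), the corresponding integral is $O(t^{3q-2})$.

For the first term of (4.10), we write (4.7) as
$$
H_t\xi+mu_a=i\partial_t^\Omega\xi+\sum_k\kappa_ku_k-F_1 .
$$
Differentiating $(u_k,\xi)=0$ gives $(u_k,\partial_t^\Omega\xi)=-(\partial_t^\Omega u_k,\xi)$. Hence
$$
(H_t\xi+mu_a,\partial_t^\Omega\xi)=-\sum_k\kappa_k(\partial_t^\Omega u_k,\xi)-(F_1,\partial_t^\Omega\xi).
$$
The sum is $O(t^{-1}\mathcal N^2)$, because
$$
|\kappa_k|\lesssim\|m\|_{\dot H^{-1}}\|\nabla|u_k|^2\|_2\lesssim\lambda^{-1}\mathcal N,\qquad|(\partial_t^\Omega u_k,\xi)|\lesssim t^{-1}\lambda\,\mathcal N .
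$$
Finally, $\|\xi\|_2+\lambda^2\|\Delta\xi\|_2\lesssim\mathcal X_3$, so (4.7) gives $\|\partial_t^\Omega\xi\|_2\lesssim t^{q-2}$. Thus $(F_1,\partial_t^\Omega\xi)=O(t^{3q-2})$.

The constants in front of $t^{-1}\mathcal N^2$ depend only on $L$ and the approximate solution. Together with (i), this proves (ii). ∎

Assume $3q\ge a_0+2$. Since $\mathcal G(t_\nu)=0$, Lemma 4.1 and (4.4) give $\mathcal N\lesssim t^{(3q-1)/2}$. As $|\kappa_k|\lesssim t^{-1}\|m\|_2$, integrating (4.5) gives the same bound for $|c_k|$. Since $\|u_k\|_{H^1}\lesssim\lambda^{-1}$, we conclude that
$$
\mathcal X_0\lesssim t^{3q/2-2}. \tag{4.11}
$$

### 4.3. Control of higher derivatives

Let $\phi=\partial_t\varepsilon$. For $s\ge1$, set
$$
\mathcal Y_s^2=\|\nabla^{s-1}\phi\|_2^2+\|\nabla^sm\|_2^2+\|\nabla^{s-1}\partial_tm\|_2^2 .
$$

**Lemma 4.2.** *For each $s\ge1$ there is $a_s\ge1$ such that, as long as $\mathcal X_3\le1$,*
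$$
\mathcal X_s\le a_s\mathcal Y_s+Ct^{-a_s}\mathcal X_{s-1}+O(t^\infty), \tag{4.12}
$$
$$
\mathcal Y_s'\le\big(a_st^{-1}+Ct^{-a_s}\mathcal X_3\big)\mathcal X_s+Ct^{-a_s}\mathcal X_{s-1}+O(t^\infty). \tag{4.13}
$$

**Proof.** We use that $u_a,n_a$ are tempered, that $H^2\subset L^\infty$, and the product estimate
$$
\|vw\|_{H^j}\lesssim\|v\|_\infty\|w\|_{H^j}+\|w\|_\infty\|v\|_{H^j}.
$$
By (4.1),
$$
\|i\phi+\Delta\varepsilon\|_{H^{s-1}}\lesssim t^{-C}\mathcal X_{s-1}+O(t^\infty).
$$
This gives (4.12). It also gives $\|\phi\|_{H^{j-1}}\lesssim t^{-C}\mathcal X_j+O(t^\infty)$ for each $j\ge1$.

Differentiating (4.1) in time, we get
$$
(i\partial_t+\Delta-n_a)\phi=u_a\partial_tm+\varepsilon\,\partial_tn_a+m\,\partial_tu_a+m\phi+\varepsilon\,\partial_tm-\partial_tf .
$$
Apply $\nabla^{s-1}$ to this equation and to (4.2). Use the $L^2$ estimate for the Schrödinger equation with the real potential $n_a$, and the energy estimate for the wave equation. Then $\mathcal Y_s'$ is bounded by the $L^2$ norms of the differentiated right sides and of $[\nabla^{s-1},n_a]\phi$. Up to $O(t^\infty)$, there are three kinds of terms.

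- The linear terms of top order are $u_a\nabla^{s-1}\partial_tm$ and $2\operatorname{Re}(\bar u_a\nabla^{s-1}\Delta\varepsilon)$. They are bounded by $C\|u_a\|_\infty\mathcal X_s\lesssim t^{-1}\mathcal X_s$.
- The other linear terms contain at most $s$ derivatives of $\varepsilon$, at most $s-1$ of $m$, or at most $s-2$ of $\partial_tm$ or $\phi$. The last case does not occur for $s=1$. These terms are bounded by $Ct^{-C}\mathcal X_{s-1}$.
- The quadratic terms satisfy, by the product estimate,
$$
\|m\phi\|_{H^{s-1}}+\|\varepsilon\,\partial_tm\|_{H^{s-1}}+\big\||\varepsilon|^2\big\|_{H^{s+1}}\lesssim t^{-C}(\mathcal X_3\mathcal X_s+\mathcal X_{s-1})+O(t^\infty).
$$

This proves (4.13). ∎

We have $\mathcal Y_s(t_\nu)=\|\nabla^{s-1}f(t_\nu)\|_2=O(t_\nu^\infty)$. Suppose that $q\ge a_s$ in (4.3), and that $\mathcal X_{s-1}\lesssim t^r$. Lemma 4.2 then yields
$$
\mathcal Y_s'\le(a_s^2/t+C)\mathcal Y_s+Ct^{r-a_s-1}.
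$$
By (4.4) and (4.12),
$$
q\ge a_s,\quad\mathcal X_{s-1}\lesssim t^r,\quad r\ge a_s^2+a_s+1\qquad\Longrightarrow\qquad\mathcal X_s\lesssim t^{r-a_s}. \tag{4.14}
$$

### 4.4. End of the proof

For large $q$, (4.11) and (4.14) with $s=1,2,3$ give
$$
\mathcal X_3\lesssim t^{3q/2-2-a_1-a_2-a_3}.
$$
Hence there is $q_0$ such that, for $q\ge q_0$ and $t^*\le T_2$, assumption (4.3) implies
$$
\mathcal X_3(t)\le C(q,B)\,t^{q+1}\qquad\text{on }[t_\nu,t^*]. \tag{4.15}
$$

Choose $T\le T_2$ with $C(q_0,1)T\le\frac12$. Then (4.15) strictly improves (4.3) for $q=q_0$ and $B=1$. Since $\mathcal X_3(t_\nu)=0$, a continuity argument and the local theory show that the solution exists on $[t_\nu,T]$, with $\mathcal X_3\le t^{q_0}$.

Iterating (4.15) on this fixed interval gives $\mathcal X_3=O(t^\infty)$, uniformly in $\nu$. Finally, (4.14) gives (3.1) for every $s$ by induction. ∎

## 5. Existence of a profile. Proof of Lemma 1.2

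On radial functions, $D=r\partial_r$ and $r^2\Delta=D(D+1)$. For $p>0$ and $h\ge0$, consider
$$
(r^2P')'=(hr^2+V)P,\qquad P(0)=p, \tag{5.1}
$$
where
$$
V(r)=\frac94\Big(\rho(r)-\frac12\int_0^1\sigma^{1/2}\rho(\sigma r)\,d\sigma\Big),\qquad\rho=P^2-p^2 .
$$
The definition of $V$ gives
$$
(2D+3)V=\tfrac92(D+1)\rho. \tag{5.2}
$$
Applying $2D$ to (5.2), we see that $(P,V/r^2)$ solves (1.2) when $h=1$.

For $r>0$, equations (5.1)–(5.2) form a smooth differential system for $(P,P',V)$. If $P$ is positive and nonincreasing on $[0,r]$, then $\rho(r)\le\rho(\sigma r)\le0$, and so
$$
\tfrac94\rho(r)\le V(r)\le\tfrac32\rho(r). \tag{5.3}
$$
In particular, the solution continues as long as it is positive and nonincreasing.

*Step 1. Solutions near the origin.* Write $P=\sum_{j\ge0}c_jr^{2j}$ with $c_0=p$, and $\rho=\sum_{j\ge1}\rho_jr^{2j}$. Then $V=\sum_{j\ge1}\beta_j\rho_jr^{2j}$, and (5.1) becomes
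$$
d_jc_j=hc_{j-1}+p\beta_j\sum_{0<i<j}c_ic_{j-i}+\sum_{0<i<j}\beta_i\rho_ic_{j-i}. \tag{5.4}
$$
Here
$$
\beta_j=\frac{9(2j+1)}{2(4j+3)},\qquad d_j=2j(2j+1)-2p^2\beta_j=2\beta_j(p_j^2-p^2),\qquad p_j=\tfrac13\sqrt{2j(4j+3)} .
$$

For $p\in[p_1,p_2]$ and $j\ge3$, we have $d_j\ge1$. The sums in (5.4) consist of products of two or three $c_i$, with positive indices adding up to $j$, and with bounded coefficients. Let $(h,c_1,c_2)$ range over a bounded set. Then, for large $C$, the series $\sum_{j\ge1}|c_j|w^j$ is majorized by the analytic solution $F$ of
$$
F=C(w+w^2+wF+F^2+F^3),\qquad F(0)=0 .
$$
So the series for $P$ converges on a fixed disc, and depends continuously on $(p,h,c_1,c_2)$.

Now take $h=1$ and $p\in(p_1,p_2)$. The cases $j=1,2$ of (5.4) give
$$
c_1=\frac p{d_1}<0,\qquad c_2=\frac{6/p+p\beta_2}{d_2}\,c_1^2>0. \tag{5.5}
$$
Let $P_p$ be the corresponding maximal solution. For $h>0$, the function $P_p(\sqrt h\,r)$ solves (5.1) with parameter $h$, and its coefficients are $h^jc_j$.

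*Step 2. Shooting.* Define two subsets of $(p_1,p_2)$:
$$
\begin{aligned}
I_-&=\{p:\ \text{for some }r_*>0,\ P_p(r_*)=0\text{ and }P_p'<0\text{ on }(0,r_*]\},\\
I_+&=\{p:\ \text{for some }r_*>0,\ P_p>0\text{ on }[0,r_*]\text{ and }P_p'(r_*)>0\}.
\end{aligned}
$$
They are disjoint. They are open by continuous dependence, since $P_p'(r)/r\to2c_1<0$ as $r\to0$. We show that neither is empty.

As $p\uparrow p_2$, the coefficient $c_1$ stays bounded and $c_2\to+\infty$. Take $h=c_2^{-1/2}$. Near the origin, the functions $P_p(\sqrt h\,r)$ converge in $C^1$ to a function $p_2+r^4+O(r^6)$. Hence $p\in I_+$ for $p$ close to $p_2$.

As $p\downarrow p_1$, we have $c_1\to-\infty$, while $c_2/c_1^2$ converges by (5.5). Take $h=1/|c_1|$. The functions $P_p(\sqrt h\,r)$ converge to a solution $P_*=p_1-r^2+O(r^4)$ of (5.1) with $h=0$. By (5.3), $(r^2P_*')'=VP_*<0$ while $P_*$ is positive and decreasing. So $P_*'<0$ up to and including the first zero of $P_*$, if there is one.

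Suppose there is none. Then $P_*$ is global and decreases to a limit $P_\infty\in[0,p_1)$, and $V\to\frac32(P_\infty^2-p_1^2)<0$.

- If $P_\infty>0$, then $P_*'\le-c/r$ for large $r$. This contradicts $P_*>0$.
- If $P_\infty=0$, then $V\to-\frac73<-\frac14$. Since $(rP_*)''=r^{-2}V\cdot rP_*$, Sturm comparison with Euler's equation produces a zero of $P_*$, again a contradiction.

So $P_*$ has a zero, and $p\in I_-$ for $p$ close to $p_1$.

By connectedness, there is $p\in(p_1,p_2)$ outside $I_-\cup I_+$. Let $P=P_p$.

*Step 3. Positivity.* Since $p\notin I_+$, we have $P'\le0$ as long as $P>0$. We claim that the inequality is strict for $r>0$.

Suppose that $P'(r_1)=0$ at some $r_1>0$ in this range. Then $P'$ has a local maximum at $r_1$, so $P''(r_1)=0$ and $P'''(r_1)\le0$. By (5.1), $V(r_1)=-r_1^2$. Differentiating (5.1) and using (5.2) and (5.3), we find at $r_1$ that
$$
\frac{r^3P'''}P=D(r^2+V)=-\tfrac72V+\tfrac94\rho\ge-3\rho>0 .
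$$
This contradiction proves the claim.

If $P$ had a first zero, $P'$ would not vanish there, by uniqueness for the linear equation (5.1) with $V$ given. This would put $p$ in $I_-$. Hence $P$ is global, positive and decreasing.

*Step 4. Decay.* The function $N=V/r^2$ is smooth on $\mathbb R^3$ by Step 1, and $N=O(r^{-2})$ by (5.3). Thus $v=rP$ satisfies $v''\ge v/4$ for large $r$, that is,
$$
(v'+v/2)'\ge\tfrac12(v'+v/2).
$$
Since $v\le pr$, this forces $v'+v/2\le0$ for large $r$. So $P$ decays exponentially, and by (5.1) so does $P'$. Now
$$
V=-\frac32p^2-\frac98r^{-3/2}\int_0^\infty\sigma^{1/2}P^2\,d\sigma+\frac94P^2+\frac98r^{-3/2}\int_r^\infty\sigma^{1/2}P^2\,d\sigma .
$$
By induction, this formula and (5.1) show that all derivatives of $P$ decay exponentially and that $N\in S^{-2}$. ∎

## 6. Invertibility of $\mathcal L(z)$. Proof of Lemma 2.1

We use the meromorphic Fredholm theorem ([GS]; see also [DZ, Appendix C]) in the following form. Let $F(z)$ be a meromorphic family of bounded operators on a Hilbert space, defined on a connected open set. Assume that at each point the principal part has finite rank coefficients and the constant Laurent coefficient is Fredholm. If $F(z)$ is invertible at one point, then $F(z)^{-1}$ is meromorphic.

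*Step 1. The dilation operator.* Let $f\in C^J(\mathbb R^3)$, and let $f_{(i)}$ be its homogeneous Taylor term of degree $i$ at the origin. For $\operatorname{Re}a>-J$, set
$$
I(a)f(y)=\sum_{i<J}\frac{f_{(i)}(y)}{a+i}+\int_0^1\sigma^{a-1}\Big(f-\sum_{i<J}f_{(i)}\Big)(\sigma y)\,d\sigma. \tag{6.1}
$$
This is the meromorphic continuation of $\int_0^1\sigma^{a-1}f(\sigma y)\,d\sigma$. Its poles are simple, with residues of finite rank. By continuation from large $\operatorname{Re}a$,
$$
(D+a)I(a)=1,\qquad\partial^\alpha I(a)=I(a+|\alpha|)\partial^\alpha. \tag{6.2}
$$
Minkowski's inequality gives
$$
\|I(a)\|_{L^2\to L^2}\le(\operatorname{Re}a-\tfrac32)^{-1}\qquad\text{for }\operatorname{Re}a>\tfrac32. \tag{6.3}
$$

Integrating the first identity in (6.2) along rays, we get for $|y|\ge1$
$$
I(a)f(y)=|y|^{-a}(I(a)f)(y/|y|)+\int_{1/|y|}^1\sigma^{a-1}f(\sigma y)\,d\sigma .
$$
Together with (6.2), this shows that $I(a)$ maps $S^b$ to $S^b$ when $\operatorname{Re}a>-b$, locally uniformly in $a$ away from the poles.

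From now on $a=2-z/2$, and
$$
G(z)=\tfrac16\big(I(a)-I(a+\tfrac32)\big).
$$
Then
$$
(2D+4-z)(2D+7-z)G(z)=1,\qquad G(z):S^b\to S^b\ \text{ for }\operatorname{Re}z<2b+4. \tag{6.4}
$$

*Step 2. The Fredholm property.* Let $p=\|P\|_\infty$, and let $s\ge2$ be an integer. We give $H^s$ the norm $(\|f\|_2^2+\|\nabla^sf\|_2^2)^{1/2}$. We claim that $(1+\mathcal KG(z))^{-1}$ is a meromorphic family of bounded operators on $H^s$ in the half-plane
$$
\operatorname{Re}z<2s-24p^2-4. \tag{6.5}
$$

In this half-plane, $\operatorname{Re}a+s>12p^2+4$. Let $f\in H^s\subset C_b^{s-2}$.

- For $|\alpha|\le s-2$, (6.1) and (6.2) give $|\partial^\alpha G(z)f|\lesssim\langle y\rangle^s\|f\|_{H^s}$.
- For $|\alpha|\in\{s-1,s\}$, (6.2) and (6.3) give $\|\partial^\alpha G(z)f\|_2\lesssim\|f\|_{H^s}$.

At top order, the constant is explicit:
$$
\|\nabla^sG(z)f\|_2\le\frac{\|\nabla^sf\|_2}{3(\operatorname{Re}a+s-\frac32)}\le\frac{\|\nabla^sf\|_2}{36p^2}. \tag{6.6}
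$$
Thus $PG(z)$, and hence $\mathcal KG(z)$, is a meromorphic family of bounded operators on $H^s$ with finite rank residues. By Rellich's theorem, $\psi\,\partial^\alpha G(z):H^s\to L^2$ is compact for $\psi\in\mathcal S$ and $|\alpha|<s$.

Fix $z$ which is not a pole. Let $f_i\rightharpoonup0$ in $H^s$ with $\|f_i\|_{H^s}\le1$, and put $v_i=PG(z)f_i$. By compactness and (6.6),
$$
v_i\to0\ \text{ in }H^{s-1},\qquad\limsup_i\|\nabla^sv_i\|_2\le\frac1{36p}.
$$
In particular $Rv_i\to0$ in $H^{s+1}$. Since $\Delta Rv=(1+N)Rv-\Pi v$, we obtain
$$
\mathcal KG(z)f_i=18\Delta(PRv_i)=-18Pv_i+o(1)\quad\text{in }H^s .
$$
Therefore $\limsup_i\|\mathcal KG(z)f_i\|_{H^s}\le\frac12$.

This means that $\mathcal KG(z)$ lies within distance $\frac12$ of the compact operators. So $1+\mathcal KG(z)$ is Fredholm of index zero. By continuity, the same holds for its constant Laurent coefficient at each pole.

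By (6.2) and (6.3), $\|G(z)\|_{H^s\to H^s}\to0$ as $z\to-\infty$. Hence $1+\mathcal KG(z)$ is invertible for very negative $z$. The meromorphic Fredholm theorem now proves the claim.

*Step 3. Conclusion.* By linearity, we may assume that the right side in Lemma 2.1 is $\ell^dg$, with $d\in\mathbb N$ and $g\in\Sigma_j$.

Choose $s_0$ such that the half-plane (6.5) contains $z=j$. On a small punctured disc around $j$, the operator $1+\mathcal KG(z)$ is invertible on $H^{s_0}$. For every $s\ge s_0$, it is then injective on $H^s$ and has index zero. So it is invertible on $H^s$, on the same punctured disc. There we define
$$
h(z)=-(1+\mathcal KG(z))^{-1}\mathcal KG(z)g,\qquad\Psi(z)=G(z)\big(g+h(z)\big).
$$
The function $h(z)$ belongs to $H^\infty$. The identity $h=-\mathcal KG(z)(g+h)$ then shows that $h(z)\in\mathcal S$, with locally uniform bounds in $z$. By (6.4),
$$
\mathcal L(z)\Psi(z)=g+h+\mathcal KG(z)(g+h)=g .
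$$
By Step 2 with $s=s_0$, the function $\Psi(z)(y)$ has at most a pole at $z=j$, of order bounded independently of $y$. Consequently
$$
\Phi(\ell)=\frac{d!}{2\pi i}\oint_{|z-j|=\delta}\frac{e^{(z-j)\ell}}{(z-j)^{d+1}}\Psi(z)\,dz
$$
is a polynomial in $\ell$, and it does not depend on the small radius $\delta$.

Given $b>j/2-2$, take $\delta<2b+4-j$. By (6.4), the coefficients of $\Phi$ belong to $S^b$. They are radial, because all the operators involved commute with rotations. Finally,
$$
\mathcal L(j+\partial_\ell)\Phi=\frac{d!}{2\pi i}\oint_{|z-j|=\delta}\frac{e^{(z-j)\ell}}{(z-j)^{d+1}}\,dz\;g=\ell^dg .
$$
The real part of $\Phi$ is the required solution. ∎
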